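\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sg}{\mathfrak{s}}
\newcommand{\er}{\mathfrak{e}}
\newcommand{\e}{\varepsilon}
\newcommand{\fy}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\de}{\delta}
\newcommand{\s}{\sigma}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\I}{\infty}
\newcommand{\lec}{\lesssim}
\newcommand{\lea}{\lessapprox}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\LR}[1]{\langle #1\rangle}
\newcommand{\EQ}[1]{\begin{equation}\begin{split}#1\end{split}\end{equation}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
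\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}
\title[Global dynamics with many bound states]{Global dynamics for the nonlinear Schr\"odinger equation with many bound states, without the Fermi golden rule}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study radial solutions of small mass to the nonlinear Schr\"odinger equation in three dimensions, with an irrational power and an analytic potential having any number of eigenvalues. Every solution below the first excited energy either blows up or splits into a ground state and a free wave, and every small excited state is unstable. Neither a non-resonance condition among the eigenvalues nor a Fermi golden rule is assumed. If there are two eigenvalues, or more generally under an explicit condition on the nodes of the eigenfunctions, the resolution into one soliton and a free wave extends past all the small excited states.
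\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Background and motivation}
A linear Schr\"odinger equation with several bound states has localized quasi-periodic solutions. A nonlinearity is expected to destroy them, so that only one soliton and a dispersive wave remain for large time. This is the simplest case of the soliton resolution conjecture in which different solitons compete.

Nakanishi \cite{N1} classified the radial solutions of small mass below the first excited energy, for the cubic equation with a potential having a \emph{single} eigenvalue. That result was extended slightly above the threshold in \cite{N2}, and to non-radial data by Masaki, Murphy and Segata \cite{MMS}. With a single eigenvalue there are no linear quasi-periodic solutions, and the small solutions are described by \cite{GNT}.

The case of several eigenvalues was studied for small data by Tsai and Yau \cite{TY}, Soffer and Weinstein \cite{SW}, Nakanishi, Phan and Tsai \cite{NPT}, and Cuccagna and Maeda \cite{CM1}; see the survey \cite{CM2}. These works rely on the mechanism found by Sigal \cite{S}. The nonlinearity is expanded in the amplitudes of the bound states. One \emph{assumes} that the eigenvalues are non-resonant, and that certain coefficients coupling them to the continuous spectrum do not vanish. The latter hypothesis is the Fermi golden rule. It can fail for particular potentials, and its verification is a separate problem for each model, even near one soliton \cite{M,CM3}. Without such hypotheses, there are general decompositions into a free wave and a weakly localized part \cite{T,LS}, but they do not identify that part. It has been identified for nonlinearities concentrated at a point, by Komech and Komech \cite{KK}.

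In this paper we identify it for a power nonlinearity, using a source of radiation which cannot be switched off by tuning the potential.

\subsection{Setting and the main results}
Consider radial solutions of
\EQ{\label{NLS}
 i\dot u=Hu-\sg F(u),\quad H:=-\Delta+V,\quad F(u):=|u|^{p-1}u,\quad u:\R^{1+3}\to\C,}
where $\sg=+$ (focusing) or $\sg=-$ (defocusing), and
\EQ{ 7/3<p<5,\qquad p\text{ is irrational}.}
The potential is as in Section \ref{ss:V}. An example is a Gaussian well of any depth without a zero eigenvalue or resonance. The conserved mass and energy are
\[ \bM(u)=\int\frac{|u|^2}{2}dx,\qquad \bE(u)=\int\frac{|\na u|^2+V|u|^2}{2}-\frac{\sg|u|^{p+1}}{p+1}dx.\]
Let $e_0<e_1<\cdots<0$ be the finitely many radial eigenvalues of $H$, with real normalized eigenfunctions $\phi_j$. A branch of small solitons $e^{i\om t}Q_j[z]$ bifurcates from each $e_j$. These are the ground states for $j=0$, and the excited states for $j\ge1$. Let $\sE_j(\mu)$ be the energy on the $j$-th branch at mass $\mu$. We say that $u$ \emph{scatters to $Q$} as $t\to\I$ if there are $\theta(t)\in\R$ and $u_+\in H^1$ such that
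\EQ{\label{scat}
 \lim_{t\to\I}\|\na(u(t)-e^{i\theta(t)}Q-e^{it\Delta}u_+)\|_{L^2}=0,}
and similarly as $t\to-\I$. The difference then tends to $0$ in $L^s$ for $2<s\le6$.

\begin{thm}\label{main}
Suppose that $H$ has at least two radial eigenvalues. There is $\mu_\star>0$ with the following property. Let $u(0)\in H^1$ be radial with $0<\bM(u)\le\mu_\star$ and $\bE(u)<\sE_1(\bM(u))$. If
\EQ{\label{bup} \sg=+\quad\text{and}\quad\|\na u(0)\|_{L^2}>2,}
then $u$ blows up in finite time in both directions. Otherwise $u$ is global and scatters to a ground state in each direction. Moreover, all the excited states $Q_j[z]$, $j\ge1$, of mass at most $\mu_\star$ are orbitally unstable in $H^1$.
\end{thm}

The number and the position of the eigenvalues are arbitrary. To go above the excited energies, recall that $\phi_j$ has exactly $j$ zeros in $r>0$, called its nodes. Consider the following condition.
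\begin{itemize}
\item[$(N_j)$] For each $\la>0$, the radial eigenfunctions with eigenvalue $e_j-\la$ or $e_j+\la$ (there are at most two) are linearly independent as functions on the nodes of $\phi_j$.
\end{itemize}

\begin{thm}\label{main2}
Suppose that $(N_j)$ holds for all $j\ge1$. This is automatic if $H$ has at most two radial eigenvalues. There is $\mu_\star>0$ with the following property. Let $u(0)\in H^1$ be radial with $\bM(u)\le\mu_\star$, and with $\bE(u)\le1$ if $\sg=+$. If \eqref{bup} holds, then $u$ blows up in finite time in both directions. Otherwise $u$ is global and scatters in each direction to a single soliton $Q_j[z]$, possibly $0$.
\end{thm}

There is no energy restriction in the defocusing case. Three limitations should be stated. The cubic equation of \cite{N1} is not covered, since the proof uses the singularity of $F$ at $0$. We do not prove \eqref{scat} in $L^2$. Finally, we do not know if $(N_j)$ is needed in Theorem \ref{main2}. Theorem \ref{rigid} describes the only alternative left when it fails.

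\subsection{Difficulties and ideas in the proof}
As in Martel--Merle \cite{MM} and Kenig--Merle \cite{KM}, the problem is reduced to a rigidity theorem for solutions that do not radiate. The reduction uses the incoming and outgoing waves of Tao \cite{T}. No virial identity can give the rigidity, since the linear equation has quasi-periodic solutions. We use instead the singularities of $F(u)$ at the zeros of $u$. When a complex root of $u(t,\cdot)$ crosses the real axis, $F(u)$ emits waves of arbitrarily high frequency $N$. However degenerate the crossing is, the amplitude contains a power of $N$ which no other term can cancel, because $p$ is irrational. Singularities force scattering also in linear problems \cite{BPS}, but here they are created by the solution.

It remains to find a crossing, and there are three regimes. If several modes have comparable size, a winding argument gives one. Near an excited state, a perturbation that lowers the energy must move a node off the real axis. Near the ground state, the perturbation decays more slowly than the soliton, and zeros appear on a distant shell where it overtakes the soliton.

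The shell is the hardest case. Its emission is smaller than a high power of the perturbation. Moreover, the wave emitted inward is reflected at the origin, and it could cancel the outward wave at any finite set of frequencies. We therefore analyze the time spectrum, a viewpoint due to \cite{KK}, to arbitrarily high order, and use frequencies $N$ much larger than the radius of the shell.

\subsection{Notation}
We identify a radial $u$ with the odd function $v(r)=\sqrt{4\pi}\,ru(r)$, so that $H=-\p_r^2+V$, $|v|\le r^{1/2}\|v_r\|_2$ and $\|v/r\|_2\lec\|v_r\|_2$. The functions $\phi_j$ are regarded in this way, and are taken positive for large $r$. Put $q:=|u|^{p-1}$.

$\Pi_k$, $k\in2^\Z$, are the Littlewood--Paley projections on the line. The function $\zeta$ is even and smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Exponents denoted by $M$ can be taken arbitrarily large. Put $D:=i\p_t$, so that $e^{-i\la t}$ has frequency $\la$, and
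\[ [f](r):=\sup_{t\in\R,\,|h|\le1}|f(t+h,r)-f(t,r)|.\]
We often use the elementary bounds, for $0<\nu\le1$,
\EQ{\label{mult}
 \|\check m\|_{L^1}\lec\|m\|_{2}^{1/2}\|m'\|_{2}^{1/2},\qquad |(1-\zeta(D/\nu))f|\lec\nu^{-1}[f].}
The index of sequences is omitted, and we pass to subsequences freely.

\subsection{Assumptions on $V$}\label{ss:V}
\begin{enumerate}
\item $V:\R^3\to\R$ is radial and real analytic.
\item Each derivative of $V$, including $V$ itself, is $O(e^{-a|x|})$ for every $a>0$.
\item $0$ is neither an eigenvalue nor a resonance of $H$.
\end{enumerate}
Let $P_c$ be the projection onto the continuous spectral subspace. By \cite{JSS},
\EQ{\label{disp}
 \|e^{-itH}P_c\|_{L^a(\R^3)\to L^{a'}(\R^3)}\lec|t|^{-3(1/a-1/2)}\qquad(1\le a\le2).}

\section{Standing waves}\label{s:sol}
We recall the standard bifurcation from a simple eigenvalue, cf.~\cite{GNT}. For small $z\in\C$ there is a solution $Q=Q_j[z]$ of $(H+\om)Q=\sg F(Q)$ with $(Q|\phi_j)=z$. It is gauge covariant and real for real $z$, and
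\[ Q_j[z]=z\phi_j+O(|z|^p),\qquad \om=-e_j+O(|z|^{p-1}).\]
The first formula holds in $C^2$ with an exponential weight, and both can be differentiated once in $z$. For $z>0$, the function $Q_j[z]/z$ has $j$ simple nodes, close to those of $\phi_j$. For large $r$ it equals $ce^{-\sqrt\om r}(1+O(e^{-\sqrt\om r}))$ with $c\sim1$. Since $\sE_j'=-\om$, the energy $\sE_j(\mu)$ is decreasing in $\mu$ and increasing in $j$.

The next lemma is the reason why Theorem \ref{main} needs no condition on the nodes.

\begin{lem}\label{lem:node}
Suppose that $b(t):=\sum_{l\ne j}\im(z_le^{-i(e_l-e_j)t})\phi_l\not\equiv0$ vanishes at every node of $\phi_j$ for all $t$. Then $(N_j)$ fails, and $\sum_l(e_l-e_j)|z_l|^2>0$.
\end{lem}
\begin{proof}
The first claim follows by separating the frequencies. The quotient $b/\phi_j$ is smooth, so $((H-e_j)b|b)=\int\phi_j^2|\p_r(b/\phi_j)|^2dr$. This is positive whenever $b(t)\ne0$, because $b\perp\phi_j$. Its time average is $\sum(e_l-e_j)|z_l|^2/2$.
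\end{proof}

\section{Blow-up}\label{s:bup}
Let $\sg=+$, $\bE(u)\le1$ and $\bM(u)\ll1$. By the Gagliardo--Nirenberg inequality
\EQ{\label{GN} \|u\|_{p+1}^{p+1}\lec\bM^{(5-p)/4}\|\na u\|_2^{3(p-1)/2},}
either $\|\na u\|_2<2$ or $\|\na u\|_2\ge\bM^{-c}$. By continuity the same alternative holds at all times. In the first case $u$ is global and bounded in $H^1$, as it always is for $\s g$ defocusing, that is for $\sg=-$.

In the second case, the virial functional
\[ K(u):=\|\na u\|_2^2-\frac12\int rV'|u|^2dx-\sg\frac{3(p-1)}{2(p+1)}\|u\|_{p+1}^{p+1}\]
equals $\frac{3(p-1)}2\bE-\frac{3p-7}4\|\na u\|_2^2+O(\bM)$, so $K\le-c\|\na u\|_2^2$. Let $I$ be the virial $\im\int\bar u\,x\cdot\na u\,dx$, truncated at radius $1$ as by Ogawa and Tsutsumi \cite{OT}. Then $|I|\lec\|\na u\|_2$, and the radial Sobolev inequality gives
\[ \dot I\le2K+C\bM\big(1+\|\na u\|_2^{(p-1)/2}\big)\le-c(1+I^2).\]
Hence the existence interval is bounded. This proves the blow-up statements.

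\section{Compact solutions}
Call a function of $t\in\R$ \emph{compact} if its range is bounded in $H^1$ and precompact in $\dot H^1$. Such a function $y$ satisfies
\EQ{\label{nonrad}
 e^{-it\Delta}y(t)\rightharpoonup0,\qquad e^{itH}P_cy(t)\rightharpoonup0\qquad(t\to\pm\I),}
as is seen by testing with functions whose spectral support avoids $0$. The main step of the paper is the following.

\begin{thm}\label{rigid}
There is $\mu_\star>0$ with the following property. Let $u\ne0$ be a compact radial solution with $\bM(u)\le\mu_\star$, and with $\sup_t\|\na u\|_2\le2$ if $\sg=+$. Then there is $j$ such that $|(u|\phi_j)|>|(u|\phi_l)|$ for all $l\ne j$ and all $t$, and one of the following holds.
\begin{enumerate}
\item $u=e^{i\om t}Q_j[z]$.
\item $j\ge1$, $(N_j)$ fails, and $\bE(u)>\sE_j(\bM(u))$.
\end{enumerate}
\end{thm}

\subsection{Asymptotic compactness}
\begin{lem}\label{lem:inout}
Let $y$ be an odd compact solution of $iy_t+y_{xx}=\sum_LG_L$, where $G_L$ is odd and supported in $|x|\le L$. Then for $\rho\ge0$,
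\EQ{\label{inout}
 &\|\Pi_ky(t)\|_{L^2(x>\rho)}+k^{-1/2}\|\Pi_ky(t)\|_{L^\I(x>\rho)}\\
 &\quad\lec\sum_L\frac{L\min(1,\sqrt{kL})}{k\LR{k(\rho-L)_+}^{M}}\sup_t\min\big(\|G_L\|_2,k^{-1}\|\p_xG_L\|_2\big).}
If $G_L=\p_xg$ with $g$ supported in $|x|\le L$, the last minimum can be replaced by $(k+1/L)\|g\|_2$.
\end{lem}
\begin{proof}
Split $\Pi_k=\Pi_k^++\Pi_k^-$ by the sign of the frequency. Let $f$ be a unit vector of $L^2(x>\rho)$, or $k^{-1/2}$ times a Dirac mass there, and put $f_s:=e^{is\p_x^2}\Pi_k^\pm f$. By \eqref{nonrad},
\EQ{\label{duh} (\Pi_k^\pm y(t)|f)=i\sum_L\int_0^{\pm\I}(G_L(t+s)|f_s)ds.}
For $\pm s\ge0$ the wave $f_s$ moves to the right. By non-stationary phase,
\[ \|\p_x^af_s\|_{L^2(x<L)}\lec k^a\LR{(ck^2|s|+k(\rho-L))_+}^{-M}\qquad(a\in\Z).\]
Integration in $s$ gives the result for $kL\ge1$. For $kL<1$ we note that only the odd part of $f_s$ matters, whose norm on $|x|<L$ gains $(kL)^{3/2}$.
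\end{proof}

Decompose $G=(V-\sg q)v$ dyadically in $|x|\sim L$. If $u$ is bounded in $H^1$, then $q\lec\min(r^{-a},r^{1-p})$ with $a=(p-1)/2<2$. Since $|\p_r(qv)|\lec q(|v_r|+|v|/r)$,
\[ L^{-1}\|G_L\|_2+\|\p_xG_L\|_2\lec\min(L^{-a},L^{1-p}).\]
Hence the right side of \eqref{inout} tends to $0$ as $\rho\to\I$ for each $k$. For $k\ge1$ it is at most a constant times
\EQ{\label{high} k^{a-3}+k^{-2}\log(2k).}

\begin{prop}\label{prop:cpt}
Let $u$ be a radial solution bounded in $H^1$ for $t\ge0$. There is $u_+\in H^1$ such that $b(t):=u(t)-e^{it\Delta}u_+$ has the following property. Every sequence $t_n\to\I$ has a subsequence along which $b(t_n+t)$ converges in $\dot H^1$, for all $t$, to a compact solution $u_\I$. Moreover
\EQ{\label{decouple} \bM(u_\I)\le\bM(u),\qquad \bE(u_\I)=\bE(u)-\|\na u_+\|_2^2/2.}
\end{prop}
\begin{proof}
For $\hat f\in C_c^\I(\R\setminus\{0\})$ we have $(G|e^{it\p_x^2}f)=O(t^{1-p})$, which is integrable. So $e^{-it\Delta}u(t)$ has a weak limit $u_+$. Formula \eqref{duh} holds for $\Pi_k^+b$. For $\Pi_k^-b$ we stop the integral at time $0$. This adds the term $1_{x>0}\Pi_k^-e^{it\p_x^2}b(0)$, whose $L^2$ norm is at most $\|\Pi_kb(0)\|_2$ and tends to $0$ as $t\to\I$. Thus the high frequencies and the spatial tails of $b$ are asymptotically small in $\dot H^1$. The low frequencies are small by the mass bound.

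Therefore $b(t_n)$ is precompact in $\dot H^1$, and the set of all limit points is compact. Since $e^{it\Delta}u_+\to0$ in $L^s$ for $2<s\le6$, the limit $u_\I$ solves \eqref{NLS}. It is a strong solution by the uniqueness in $L^\I_tH^1$ \cite{K}. Finally, \eqref{decouple} follows from $e^{-it\Delta}b(t)\rightharpoonup0$ in $H^1$.
\end{proof}

\subsection{Small compact solutions}
\begin{lem}\label{lem:decay}
A compact solution satisfies $|u|\lec\LR{r}^{-3/2+\e}$ for each $\e>0$, and $v$ is bounded in $H^s(\R)$ for some $s>3/2$. The bounds depend on $u$ only through $\|u\|_{L^\I_tH^1}$.
\end{lem}
\begin{proof}
By \eqref{high}, $v$ is bounded in $H^s$ for $s<\min(2,3-a)$. If $a\ge3/2$, this allows us to replace $a$ by any number greater than $(p-1)(a-3/2)$, which is at most $2-4(2-a)$. After finitely many steps $a<3/2$, as required.

Next suppose that $|v|\lec r^{-\beta}$ for $r\ge1$, which is true for $\beta=0$. We have $|\Pi_{\le k}v|\lec k^{1/2}$. For $k\ge r^{-1+2\e}$, \eqref{inout} gives
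\[ |\Pi_{>k}v(r)|\lec k^{-1/2}r^{1-(p-1)(1+\beta)}+r^{-M}.\]
Optimizing in $k$, we may replace $\beta$ by $\min\{(p-2+(p-1)\beta)/2,\,1/2-\e\}$. Since $p>7/3$, we reach $1/2-\e$ in finitely many steps.
\end{proof}

From now until Section \ref{s:last}, $u$ is a sequence of counterexamples to Theorem \ref{rigid} with $\bM(u)\to0$. By compactness, the virial identity truncated at a large radius gives $\inf_tK(u(t))\le0$. Combining it with the conservation of energy, and with \eqref{GN} if $\sg=+$, we get
\EQ{\label{rho}
 \varrho:=\sup_t\|\na u\|_2\lec\sup_t\|e^{-r}u\|_2\to0.}
By Lemma \ref{lem:decay} and interpolation, there is $\e_0\in(0,1/2)$ such that
\EQ{\label{qsmall} q\le o(1)\LR{r}^{-2-\e_0}.}
We renormalize by $v:=\sqrt{4\pi}\,ru/\varrho$. Then $\|v_r\|_2\le1$ and
\EQ{\label{eqv}
 iv_t=Hv+\gamma\cN(v),\qquad\cN(v):=r^{1-p}F(v),\qquad0\ne\gamma\to0.}

\begin{lem}\label{lem:lin}
Let $y$ be a sequence of odd compact solutions of $iy_t=Hy+g$ with
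\[ \sup_t\|y_r\|_2\lec1,\qquad\sup_t\|\LR{r}^{2+\e_0}(|g_r|+|g|/r)\|_2\to0.\]
Then $|y_r|\lec1$. Along a subsequence, any sequence of time translates of $y$ converges in $\dot H^1$, locally uniformly in $t$, to a function $\sum_lz_l\phi_le^{-ie_lt}$.
\end{lem}
\begin{proof}
Lemma \ref{lem:inout} gives $k\|\Pi_ky\|_2\lec k^{\e_0}$ for $k\le1$, the bound $k^{-1}\log(2k)$ for $k\ge1$, and uniform smallness of the spatial tails. This proves the bound on $y_r$ and the compactness. As a function on $\R^3$, $g$ tends to $0$ in $L^2\cap L^a$ for some $a<6/5$. By \eqref{nonrad}, $P_cy$ is the Duhamel integral of $P_cg$ from $-\I$, which tends weakly to $0$ by \eqref{disp}. The discrete components solve $i\dot z_l=e_lz_l+o(1)$.
\end{proof}

In particular the lemma applies to $v$. By \eqref{rho}, at least one of the resulting limits is not $0$.

\begin{lem}\label{lem:ext}
If $\rho$ exceeds a fixed constant and $|v|\le\de$ on $\R\times[\rho-2,\rho]$, then
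\[ |v|\lec\rho^2\de r^{1/2}\quad(r\ge\rho),\qquad [v](r)\lec\rho^2\de r^{-13/10}+r^{-M}\quad(r\ge C_M\rho).\]
\end{lem}
\begin{proof}
Let $\beta:=\sup_{t,\,r\ge\rho-2}|v|r^{-1/2}$. Multiply $v$ by a cutoff equal to $0$ for $r<\rho-2$ and to $1$ for $r>\rho-1$, and call the product $y$. Its source consists of commutator terms of size $\de$ in $|x|\le\rho-1$, and of pieces with $L\gtrsim\rho$ and $\|G_L\|_2\lec\beta L^{-1-\e_0}$. By Lemma \ref{lem:inout},
\[ \|\p_x\Pi_{\le1}y\|_2+\|\Pi_{>1}y\|_{L^\I(x>\rho)}\lec\rho^2\de+\rho^{-\e_0/2}\beta.\]
Hence $\beta\lec\rho^2\de$.

Now let $r\ge16\rho$ and $k\sim r^{-9/10}$. The equation gives $|\p_t\Pi_{\le k}v(r)|\lec\beta r^{-13/10}+r^{-M}$. For the frequencies above $k$, apply \eqref{inout} to $v(t+h)-v(t)$, whose source is $O(\LR{r}^{-2-\e_0}[v])$. With $d(r):=\sup_{s\ge r}s^{-1/2}[v](s)\lec1$, we obtain
\[ d(r)\lec r^{-1/20}d(r/8)+\beta r^{-9/5}+r^{-M}.\]
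Iterate this finitely many times.
\end{proof}

\section{Radiation from zeros}\label{s:zero}
\subsection{Linear waves and their crossings}
We consider two types of solutions $U(t,x)$ of linear equations.
\begin{itemize}
\item[(I)] A fixed $U=\sum_lz_l\phi_l(x)e^{-ie_lt}\ne0$, with $x=r$ in a bounded interval $[0,C_*]$.
\item[(II)] A sequence $U=\sum_{\s=0}^Jc_\s e^{-k_\s x+ik_\s^2t}$ with a non-zero limit, where $J$ is fixed and $c_\s\in\C$, $k_\s\ge0$ are bounded. Here $x=r-R\ge-C_*$ and $R\sim\ell$.
\end{itemize}
In both cases $C_*$ is an arbitrary constant, and $\ell\to\I$ is an auxiliary sequence.

Following the idea of Robinson's asymptotic numbers \cite{R}, call a sequence \emph{negligible} if it is $O(\ell^{-M})$ for all $M$, and \emph{moderate} if its modulus lies between $\ell^{-C}$ and $\ell^C$. Every bounded sequence has a subsequence of one of these kinds. The frequency $N$ is chosen last. We let $\log N/\log\ell\to\I$ so slowly that $\log N=o(\ell)$, and that the finitely many negligible sequences which occur are $O(N^{-\I})$. Then moderate sequences are $N^{o(1)}$.

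Let $U$ be a fixed wave with a zero at $(0,0)$, after translation, and let $n$ be its order in $x$. The order is finite, since $U$ cannot vanish on a time slice. Give $x$ degree $1$ and $t$ degree $2$. By the equation, the leading part of $U$ is a multiple of $P_n:=e^{it\p_x^2}x^n$. This is a rescaled Hermite polynomial, so its roots are distinct real multiples of $\sqrt{-it}$, symmetric about $0$.

Put $t=\tau^2$, $x=\tau y$, and apply the implicit function theorem. For small $t\ne0$, the $n$ roots of $U(t,\cdot)$ near $0$ are simple and asymptotic to those of $P_n$. For real $t\ne0$ they lie in equal numbers above and below the real axis, except for one \emph{central root} if $n$ is odd. The central root is even in $\tau$, hence holomorphic in $t$. Write it as $X(t)+iY(t)$, with $X,Y$ real for real $t$. A real zero is a \emph{crossing} if $n$ is odd and $Y$ changes sign. It is then an isolated zero of $U:\R^2\to\C$ of degree $\pm1$.

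Let $U^*(t,x):=\overline{U(\bar t,\bar x)}$. A point of $\C^2$ is \emph{special} if it is a zero of $(U,U_x)$, or an isolated zero of $(U,U^*)$. We have just seen that the zeros of $(U,U_x)$ are isolated too. The number of special points with $t$ bounded, and with $x$ in a small fixed complex neighborhood of its range, is uniformly bounded. This is clear for (I). For (II) the range of $x$ is unbounded, but the sets in question form a family definable in $\R_{\mathrm{an},\exp}$. That structure is o-minimal \cite{DM}, so the members of a definable family have a uniformly bounded number of isolated points.

\begin{lem}\label{lem:cross}
A fixed wave of either type with at least two time frequencies has a crossing. For type {\rm(I)} there is one with $r>0$.
\end{lem}
\begin{proof}
Suppose not. Take $x_1<x_2$, positive for (I), such that the lines $x=x_i$ contain no real special point and $U(\cdot,x_i)\not\equiv0$. Every real zero on these lines then belongs to a curve of simple real roots. Put
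\[ \Theta(t):=\int_{x_1}^{x_2}\im\frac{U_x}{U}\,dx,\qquad\alpha_i(t):=\int_0^t\im\frac{U_t}{U}(s,x_i)\,ds.\]
A root approaching the interval contributes to $\Theta$ the amount $\pi$ times the sign of its imaginary part, while real roots contribute nothing. As there is no crossing, all discontinuities of $\Theta$ are removable. Also $\Theta$ is bounded, since the time translates of $U$ form a precompact family with non-zero limits. But $\Theta-\alpha_2+\alpha_1$ is constant modulo $\pi$. Hence $\alpha_2-\alpha_1$ is bounded.

For (II), different terms dominate at $x_1\ll0$ and at $x_2\gg0$, a contradiction. For (I), let $l$ be the largest index with $z_l\ne0$. Then $\alpha_2=-e_lt+O(1)$ for large $x_2$. The lower eigenfunctions have fewer nodes, so there is a node of $\phi_l$ where $U\not\equiv0$ in $t$. Let $l'<l$ be the largest index that survives there. For a large fixed $T$ and for $x_1$ close to this node, the term $l'$ dominates on the line $\im t=T$. Apply the argument principle on $[0,t]\times[0,T]$, counting real zeros with weight $1/2$. The vertical sides contribute $O(1)$, so $\alpha_1(t)\ge-e_{l'}t-O(1)$. This is again a contradiction.
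\end{proof}

\subsection{Times without emission}
Let $t_0$ be a bounded real sequence. We may assume that its distance to the time coordinate of each special point is negligible or moderate.

\begin{lem}\label{lem:quiet}
Let $\e>0$ and $\xi\sim N$. Suppose that $a(t,x)$ is supported in
\[ N^{-2+\e}\le|t-t_0|\le2N^{-1/4},\qquad x\le N,\]
within the range of $x$, and that $|\p_t^\alpha\p_x^\beta a|\lec|t-t_0|^{-\alpha}N^\beta$ for all $\alpha,\beta$. Then
\[ \iint r^{1-p}F(U)\,a\,e^{i\xi^2t}\,dx\,dt=O(N^{-\I}).\]
\end{lem}
\begin{proof}
Fix $(t_*,x_*)$ in the support, and let $d:=|t_*-t_0|/2$. Put
\[ \tilde U(s,y):=\frac{U(t_*+ds,x_*+\sqrt d\,y)}{\max_{i\le n_0}d^{i/2}|\p_x^iU(t_*,x_*)|}.\]
For (I), $n_0$ is the maximal order of the zeros. For (II), $n_0=J$, and we note that $U$ solves an ordinary differential equation in $x$ of order $J+1$ with bounded coefficients. In both cases $\tilde U$ is bounded on fixed polydiscs, and each of its limits is a non-zero polynomial solution of the free equation.

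There is no special point in the unit polydisc. Since isolated zeros of holomorphic maps $\C^2\to\C^2$ persist under perturbation, it follows that $|\tilde U|+|\tilde U_y|\gtrsim1$ at the origin. So on a smaller fixed polydisc, either $|\tilde U|\sim1$, or
\[ \tilde U=(y-X(s)-iY(s))B(s,y),\qquad |B|\sim1,\quad|X|,|Y|\le1/2,\]
with $X,Y,B$ holomorphic. Moreover $Y$ is identically zero or has no zero. In the latter case, Harnack's inequality for $\log|Y|$ gives $|Y^{(i)}|\lec|Y||\log|Y||^i$ on a smaller disc. For real $y'$ and $s$, the derivatives of $F(y'-iY)$ in $s$ are then bounded by $|Y||\log|Y||^C$, because $p>1$. Hence in all cases, all derivatives of $F(\tilde U)$ along the field $\p_s+X'\p_y$ are bounded, with $X=0$ in the first case.

Use a partition of unity with $O(N^C)$ such boxes. For (I), take each box either centered on $r=0$, or at a distance from it comparable with its width. In the former case the root is $r=0$, and $r^{1-p}F(U)=rF(U/r)$. Each integration by parts along the field gains $(N^2d)^{-1}N\sqrt d\lec N^{-\e/2}$.
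\end{proof}

\subsection{Emission at a crossing}
Let $\bar p:=\lceil p\rceil$. For $y\in\R\setminus\{0\}$ and $w\in\C$, let $\cR(y,w)$ be the remainder of the real Taylor expansion of $F(y+w)$ at $y$, after the terms of degree at most $\bar p$. The coefficients of degree $i$ are homogeneous in $y$ of degree $p-i>-1$. We have
\EQ{\label{rem}
 |\cR(y,w)|&\lec|w|^{\bar p}|y|^{p-\bar p}\min(1,|w|/|y|),\\
 \int_\R\cR(y,w)\,dy&=ic_p|\im w|^p\im w,\qquad c_p:=\frac{\sqrt\pi\,\Gamma(-p/2)}{\Gamma((1-p)/2)}\ne0.}
To see the identity, take Hadamard finite parts. As $p\notin\Z$, they vanish for the Taylor terms and are translation invariant. So we may assume that $w$ is imaginary, and then the even part of $F(y+w)$ gives a Beta integral.

For a real $\chi\in C_c^\I(1,2)$, consider the wave focusing at $(t_0,x_0)$:
\EQ{\label{Psi0}
 \Psi_0:=\frac1N\int\chi(\xi/N)a(\xi,x)e^{-i\xi(x-x_0)-i\xi^2(t-t_0)}d\xi.}
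Here $a=1$ for (II). For (I), $a$ is a fixed classical symbol, $a\sim1+\sum_{i\ge1}a_i(x)\xi^{-i}$.

\begin{prop}\label{prop:emit}
Suppose that $U$, or its limit for type {\rm(II)}, has at least two time frequencies. Then there are a bounded real sequence $(t_0,x_0)$, a function $\chi$ and a small $\e>0$ such that
\[ I_0:=\iint\zeta(N^{2-\e}(t-t_0))\,\zeta(N^{1-2\e}(x-x_0))\,r^{1-p}F(U)\overline{\Psi_0}\,dx\,dt\]
satisfies $|I_0|\ge N^{-C}$. For type {\rm(I)}, the point is fixed and $x_0>0$.
\end{prop}
\begin{proof}
\emph{Step 1: choice of the point.} We claim that there is a point, which we translate to $(0,0)$, such that on a polydisc of moderate radius and up to a negligible error,
\EQ{\label{normal}
 U=b_0(x-X(t)-iY(t))B(t,x),\qquad X(0)=0,\qquad Y=b_1t^m+\cdots.}
Here $m\ge1$, $b_0$ and $b_1$ are moderate, and $B=P_n/x$ plus terms of higher degree, with $n$ odd. The Taylor coefficients of order $i$ of $X,Y,B$ are $O(\ell^{C(1+i)})$. For (I), any crossing will do.

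For (II), take a crossing of the limit, and a small fixed rectangle around it. Let $\operatorname{Res}(t)$ be the resultant of the Weierstrass polynomials in $x$ of $U$ and $U^*$ there. Its limit is not identically zero. Indeed, in the limit the non-central roots of $U$ and $U^*$ are asymptotic to real multiples of $\sqrt{-it}$ and $\sqrt{it}$ respectively, and the central roots differ. So some derivative of $\operatorname{Res}$ of fixed order $m_0$ is bounded below, after shrinking the rectangle. In particular, $U$ has boundedly many real zeros in the rectangle, with total degree $\pm1$.

Group together the zeros at negligible distance from each other. At a zero in each group, let $n$ be the first order for which $\p_x^nU$ is moderate. On the boundary of a parabolic box of radius $\ell^{-C}$, with $C$ large, $U$ is a multiple of $P_n$ up to an error that is $o(1)$ relative to the maximum. If $n$ is even, then $P_n$ is even in $x$ and does not vanish off the origin, so the group has degree $0$. Hence some group has odd $n$. Choose the origin in it.

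Subtract the negligible terms $\p_x^iU(0,0)P_i/i!$ for $i<n$. The new solution has exact order $n$, and the implicit function argument above gives its central root and the factorization on a polydisc of moderate radius. Its resultant has the same limit as before and contains the factor $2iY$. Therefore $\sup_{|t|\le\tau}|Y|\gtrsim\tau^{m_0}$ on that disc. Taking $\tau=\ell^{-C}$ with $C$ large, we see that one of the first $m_0$ Taylor coefficients of $Y$ is moderate. Dropping the negligible ones before it gives \eqref{normal}. Negligible changes of $U$ do not matter, since $F$ is locally Lipschitz.

\emph{Step 2: rescaling.} Put $h:=1/N$, $t=h^2s$, $x=X(t)+hy$ and $Y_h(s):=Y(h^2s)/h$. The spatial cutoff varies only where $\Psi_0=O(N^{-\I})$, so we may shift it by $X$. Up to $O(N^{-\I})$, $I_0$ is a moderate multiple of $h^{np+3}$ times
\EQ{\label{resc}
 \int\chi(\xi)\iint\zeta(h^\e s)\zeta(h^{2\e}y)F(y-iY_h)\,\Gamma_h\,e^{i\xi y+i\xi^2s}\,dy\,ds\,d\xi.}
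Here $\Gamma_h$ is the product of $F(h^{1-n}B)$, $(r/r_0)^{1-p}$, $\bar a$ and $e^{i\xi X/h}$, and $r_0$ is the radius of the chosen point. Note that $B_0:=P_n(s,y)/y$ does not vanish on $\R^2\setminus\{0\}$. Split $F(y-iY_h)$ into its Taylor terms and $\cR(y,-iY_h)$.

\emph{Step 3: the Taylor terms.} Expand their product with $\Gamma_h$ in powers of $h$. The remainder after $M$ terms is $O(N^C(hN^{3\e})^M)$. The coefficient of $h^i$ is a finite sum, with factors of size at most $N^{o(1)}$, of terms $\xi^\alpha\Theta(s,y)$. Here $\alpha\in\Z$, and $\Theta$ is locally integrable and homogeneous of degree $np+i+\alpha$. It is a homogeneous function of $y$ times a function smooth off the origin.

By integration by parts in $s$, the cutoffs can be removed at the cost $O(N^{-\I})$. By scaling, each term then contributes a multiple of $\int\chi(\xi)\xi^{-np-3-i}d\xi$. We require these moments to vanish for $0\le i\le M$. For large $M$, the Taylor terms then contribute less than any prescribed power of $h$.

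\emph{Step 4: the remainder.} The function $\Gamma_h$ is $C^1$ in $y$, with norm $O(N^{C\e})$. By \eqref{rem}, the $y$-integral of the remainder is
\[ -ic_p|Y_h|^pY_h\,\Gamma_h|_{y=0}+O(|Y_h|^{\bar p+1}N^{C\e}).\]
We have $Y_h=b_1h^{2m-1}s^m+\cdots$, and $B_0(s,0)$ is a non-zero multiple of $s^{(n-1)/2}$. So the leading term is an even or odd homogeneous function of $s$, of degree $\beta:=(m+\frac{n-1}2)p+m$. Since $\beta\notin\Z$, its Fourier transform at $\xi^2$ is a non-zero multiple of $\xi^{-2\beta-2}$. Now
\[ (2\beta+2)-(np+3)=(2m-1)(p+1)\notin\Z.\]
Hence we can choose $\chi$ with the vanishing moments of Step 3 and with $\int\chi\,\xi^{-2\beta-2}d\xi=1$. For small $\e$, the modulus of \eqref{resc} is then comparable with $|b_1h^{2m-1}|^{p+1}$.
\end{proof}

\subsection{Exclusion of several modes}
\begin{prop}\label{prop:one}
Every limit $U$ of time translates of $v$ contains at most one mode.
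\end{prop}
\begin{proof}
Suppose not, and take $t_0$, $r_0=x_0$, $\chi$, $\e$ from Proposition \ref{prop:emit}. The Jost solutions of $H$ are $e^{\pm i\xi r}$ times classical symbols. So for large $\xi$ there is a solution
\[ \psi=a(\xi,r)e^{-i\xi r}+\tilde a(\xi,r)e^{i\xi r}\]
of $H\psi=\xi^2\psi$ with $\psi(0)=0$, where $a$ is as in \eqref{Psi0} and $\tilde a$ is a symbol of order $0$. Let
\[ \Psi:=\frac1N\int\chi(\xi/N)e^{i\xi r_0}\psi\,e^{-i\xi^2(t-t_0)}d\xi.\]
By \eqref{nonrad} and \eqref{eqv}, $\iint\cN(v)\overline\Psi=0$. For fixed $N$, \eqref{mult} gives $\|\Psi(\cdot,r)\|_{L^1_t}\lec\LR{r}^{1/2}$. By Lemma \ref{lem:ext}, the $t$-integral is $O(r^{1/2}[\cN(v)])=O(r^{-7/5})$ for large $r$, uniformly along the sequence. Passing to the limit, we obtain $\iint\cN(U)\overline\Psi=0$ for every large $N$.

Now let $N\to\I$. For $r$ beyond a large constant, one term of $U$ dominates on $|\im t|\le1$. There $\cN(U)$ is holomorphic in $t$ and decays exponentially in $r$, so this region contributes $O(N^{-\I})$. For bounded $r$, the times $|t-t_0|\ge N^{-1/4}$ contribute $O(N^{-\I})$ by non-stationary phase in $\xi$, and the intermediate times do so by Lemma \ref{lem:quiet}. For $|t-t_0|\le2N^{-2+\e}$, the wave coming from $\tilde a$ is $O(N^{-\I})$, and so is $\Psi_0$ in $|r-r_0|\ge N^{-1+2\e}$. Thus $I_0=O(N^{-\I})$, a contradiction.
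\end{proof}

\section{Modulation and linearized equation around a soliton}
\subsection{Modulation}
The energy is conserved, so all limits of time translates of $v$ have the same non-zero linear energy. By Proposition \ref{prop:one} they lie on finitely many disjoint circles, and by continuity in $t$ on one of them. Thus there is $j$ such that $z(t):=(v|\phi_j)=|z|e^{i\theta(t)}$ satisfies $|z|\sim1$, and
\[ W:=v-\Phi[z(t)]\perp\phi_j,\qquad A:=\sup_t\|W_r\|_2\to0,\qquad\Phi[z]:=Q_j[\varrho z]/\varrho.\]
This proves the first assertion of Theorem \ref{rigid}. The equation for $z$ gives $\dot z=i\om(|z|)z+o(A)$. If $A=0$ then $u$ is a soliton, so we assume $A>0$ and put $\ell:=\log(1/A)$.

Since $F\in C^2$, \eqref{qsmall} shows that Lemma \ref{lem:lin} applies to $W/A$. Choose $t_A$ with $\|W_r(t_A)\|_2\ge A/2$. Then
\EQ{\label{wlim}
 A^{-1}(e^{-i\theta}W)(t_A+t)\to w_\I:=\sum_{l\ne j}z_l\phi_le^{-i(e_l-e_j)t}\ne0.}

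\begin{lem}\label{lem:alt}
If $j\ge1$ and $\im w_\I$ vanishes at every node of $\phi_j$ for all $t$, then the second alternative of Theorem \ref{rigid} holds.
\end{lem}
\begin{proof}
Expand $\bE+\om\bM$ at its critical point $Q_j[\varrho z(t_A)]$, and use $\sE_j'=-\om$. At $t=t_A$ this gives
\[ 2\varrho^{-2}\{\bE(u)-\sE_j(\bM(u))\}=((H-e_j)W|W)+o(\|W\|_2^2).\]
The form is coercive on $P_cW$, and its discrete part is $A^2\{\sum(e_l-e_j)|z_l|^2+o(1)\}$. Now use Lemma \ref{lem:node}.
\end{proof}

Hence we may assume that
\EQ{\label{nondeg} j=0,\quad\text{or}\quad\im w_\I\not\equiv0\text{ at some node of }\phi_j.}

By the conservation of energy, $|z(t)|=|z(0)|+O(A)$ for all $t$. Let $\fy:=\Phi[|z(0)|]$, with frequency $\om=\ka^2$ and nodes $r_1,\dots,r_j$. Put $\tilde w:=e^{-i\theta}v-\fy$. Then
\[ |\tilde w|\lec A\min(r,r^{1/2}),\qquad|\tilde w_r|+|\dot\theta-\om|\lec A.\]
To \emph{freeze} at a given time means to translate that time to $0$, rotate the phase so that $\theta(0)=0$, and put $w:=e^{-i\om t}v-\fy$. Then $|w-\tilde w|\lec A|t||v|$. The vector $\mathbf w=(w,\bar w)$ solves
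\EQ{\label{lineq}
 \mathbf w_{rr}&=\{\operatorname{diag}(\om-D,\om+D)+\mathbf V\}\mathbf w+\gamma\mathbf S,\qquad\mathbf S=(S,\bar S),\\
 S&:=\cN(\fy+w)-\cN(\fy)-\cN'(\fy)w,}
where $\mathbf V$ is a real symmetric matrix with $|\mathbf V|\lec e^{-(p-1)\ka r}$. We also write the first row as $w_{rr}=(\om-D)w+f$.

Fix $r_*$ beyond the nodes. For $0<a\le1$ define
\[ R(a):=\sup\{\rho\ge r_*\mid|\tilde w|\le a\fy\text{ on }\R\times[r_*,\rho]\}.\]

\begin{lem}
If $j=0$, then $R(1)\lec\ell$.
\end{lem}
\begin{proof}
Otherwise $\rho:=\min(R(1),\ell^2)\gg\ell$. Freeze at $t_A$. For $r\le\rho$ we have $|w|\lec\fy$ and $|f|\lec A\LR{t}e^{-\ka r}$. Take $l$ with $z_l\ne0$, and a fixed bump function $\pi$ around $e_l-e_0$, so narrow that $k:=\sqrt{\om-\la}\le\ka'<\ka$ on its support. Apply Green's formula on $[r,\rho]$ with the kernel $\pi(\la)\sinh(k(r'-r))/k$, cut off smoothly on $[\rho-1,\rho]$. It gives
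\[ |\pi(D)w(0,r)|\lec Ae^{-\ka r}+e^{-(\ka-\ka')\rho/2}.\]
The last term is $o(A)$. By \eqref{wlim} we get $|\phi_l|\lec e^{-\sqrt{-e_0}\,r}$, which is false.
\end{proof}

Fix $C_0$ such that $R(1)<C_0\ell$ if $j=0$, and $\ka C_0\ge2$ if $j\ge1$. For a small $\eta>0$, put
\[ R':=\min(R(A^\eta),C_0\ell),\qquad\de':=\fy(R'),\qquad\er:=\de'^{\,p}+1_{j\ge1}A^{p+1}.\]
Then $R'\sim\ell$ and $A^C\le\de'\lec A^{1-2\eta}$. Below, \emph{the constants $c,C$ in exponents do not depend on $\eta$}, which is chosen after them. Multiplicative constants and numbers of terms may depend on $\eta$. We write $\lea$ for an inequality up to a factor $A^{-o(1)}$.

Apply Lemma \ref{lem:ext} with $\rho=R'$. Its term $r^{-M}$ is harmless for $r\ge A^{-\e}$, while for $r\le A^{-\e}$ we can use its first bound; here $\e>0$ is arbitrary. So for all $t$ and $r\ge R'$,
\EQ{\label{ext}
 &|v|\lea\de'r^{1/2},\qquad[v]\lea\de'r^{-13/10},\qquad|S|+|f|\lea\de'^{\,p},\\
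 &\int_r^\I s^{1/2}[\cN(v)](s)\,ds\lea\de'^{\,p}r^{-2/5}.}

\subsection{The time spectrum}
Let $\cG(\la;r,r')$ be the outgoing Dirichlet Green function of $-\p_r^2+\operatorname{diag}(\om-\la,\om+\la)+\mathbf V$.

\begin{lem}
There is a symmetric set $\Sigma_1\subset\R$ of bounded cardinality and diameter, containing $0$ and $\pm\om$, such that with $d:=\min(1,\operatorname{dist}(\la,\Sigma_1))$,
\[ |\p_\la^a\cG|\lec_a d^{-C(1+a)}\LR{\la}^{-(1+a)/2}(1+r+r')^a\qquad(a\ge0).\]
\end{lem}
\begin{proof}
By symmetry let $\la\ge0$. The free Green function $\cG_0$ has the diagonal entries $(e^{-k|r-r'|}-e^{-k(r+r')})/2k$, with $k=\sqrt{\om\mp\la}$, and it satisfies the bound. Use the variable $k=\sqrt{\om-\la}$, which runs over $[0,\ka]\cup(-i[0,\I))$. On the continuous functions with weight $e^{-cr}$, the operator $\cG_0\mathbf V$ is compact and holomorphic in $k$ near that path. It is $O(1/|k|)$ at infinity, and it converges along our sequence.

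By the analytic Fredholm theorem, the inversion of $1+\cG_0\mathbf V$ reduces locally to a finite determinant, whose limit is not identically zero. By Rouch\'e's theorem it has boundedly many zeros $k_i$, and the inverse is $O(\prod|k-k_i|^{-1})$ for bounded $k$. Include $\pm\operatorname{Re}(\om-k_i^2)$ in $\Sigma_1$, and differentiate $\cG=\cG_0-\cG_0\mathbf V(1+\cG_0\mathbf V)^{-1}\cG_0$.
\end{proof}

Let $\pi(\la)$ be smooth at a scale $\nu$, supported in $d\ge\nu$, and constant outside a bounded set. By \eqref{mult} on dyadic blocks, the time kernel of $\pi\cG$ has $L^1$ norm $O(\nu^{-C}(1+r+r')^{1/2})$. If $r,r'\le1/\nu$, its part in $|t|\ge T:=\nu^{-C'}$ has norm $O(\nu^\I)$, for a suitable $C'$. Moreover
\EQ{\label{green} \pi(D)\mathbf w=-\gamma\int_0^\I(\pi\cG)(D;r,r')\mathbf S(r')\,dr'.}
This is Green's formula on each dyadic block, with a smooth cutoff at a large radius $\rho$. By \eqref{mult} and \eqref{ext}, the boundary terms are $O(\rho^{1/2-13/10})$ for each member of the sequence. The same remark justifies the other uses of Green's formula below.

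We set $\nu:=A^{c_1}$, with $c_1>0$ so small that $T$ and the powers $\nu^{-C}$ below are at most $A^{-1/8}$. An estimate holds \emph{on the window} if it holds for $|t|\le aT$ for each fixed $a$. On the window,
\[ |w|\lec A^{1/2}\min(r,1)\quad(r\le R'),\qquad|w|\lec A^\eta\fy\quad(r_*\le r\le R').\]
For $r\le R'$, let $S_\flat(w)$ be the Taylor polynomial of $S$ in $(w,\bar w)$. We take it of degree $\bar p$ on small fixed intervals around the nodes, and of a large degree $K$ elsewhere. Off those intervals $S-S_\flat=O(A^{\eta K})$, which is $O(A\er)$ for large $K$. On them, \eqref{rem} bounds $S-S_\flat$ by $\nu^{-C}A^{p+1}$ in $L^1_rL^\I_t$. Since $p>2$, the map $S_\flat:L^\I_{t,r}\to L^1_rL^\I_t$ has Lipschitz constant $\lea A^{1/2}$ on functions obeying the above bounds.

\begin{lem}\label{lem:spec}
There is a real even multiplier $P$ with an $L^1$-bounded kernel, supported in boundedly many intervals of length $O(\nu)$ in a bounded set, such that for any freezing time
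\[ |(1-P)w|\lea\nu^{-C}\er\qquad\text{on the window, for }r\le1/\nu.\]
\end{lem}
\begin{proof}
Let $\Sigma_{a+1}$ be the set of sums of $K$ elements of $\Sigma_a$, and put
\[ 1-P_a:=\prod_{\s\in\Sigma_a}\Big(1-\zeta\Big(\frac{D-\s}{(2K)^a\nu}\Big)\Big).\]
The function $P_aw$ obeys the same bounds as $w$, and $(1-P_{a+1})S_\flat(P_aw)=0$. Apply \eqref{green} with $\pi=1-P_{a+1}$, subtracting $S_\flat(P_aw)$ from $S$ in $r'\le R'$. In $r'\ge R'$ use \eqref{ext} and \eqref{mult}, noting that $\pi$ vanishes near $\pm\om$. If $d_a$ bounds $(1-P_a)w$, we obtain
\[ d_{a+1}\lea\nu^{-C}(A^{1/2}d_a+\er).\]
Finitely many iterations give the claim.
\end{proof}

\subsection{The shell}
We say that \emph{there is a shell} if $R'<C_0\ell$. Otherwise $j\ge1$ and $\de'^{\,p}\lec A^{2p}$. Put $L:=\nu^{-1/100}$.

\begin{lem}\label{lem:shell}
Suppose that there is a shell. Then $R:=R(1)\le R'+C\eta\ell$, so that $\de:=\fy(R)\ge A^{C\eta}\de'$. For any freezing time,
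\[ v(t,r)=\de\,U(t,r-R)+O(\de'\nu^{1/20})\qquad(|t|\le L,\ R'\le r\le L),\]
where $U=e^{-\ka x+i\ka^2t}+\sum_\s c_\s e^{-k_\s x+ik_\s^2t}$ is of type {\rm(II)}, and $0\le k_\s\le\ka-g$ for a fixed $g>0$. For a suitable freezing time, the limit of $U$ has at least two time frequencies.
\end{lem}
\begin{proof}
Split $P$ into $\pi_0:=P\zeta((D-\om)/\sqrt\nu)$ and boundedly many pieces $\pi_\s$ of width $O(\nu)$, around points $\la_\s$ with $|\la_\s-\om|\ge\sqrt\nu$. Put $\la_0:=\om$. Each piece solves $(\pi_\s w)_{rr}=(\om-D)\pi_\s w+\pi_\s f$. There are three cases, in each of which we use \eqref{ext}.

If $\la_\s>\om$, Green's formula on $[r,\I)$ gives $|\pi_\s w|\lea\nu^{-C}\de'^{\,p}$.

If $\la_\s<\om$, put $k(\la):=\sqrt{\om-\la}$ and $k_\s:=k(\la_\s)$. The Dirichlet problem on $[R',\I)$ gives $\pi_\s w(r)=e^{-k(D)(r-R')}\pi_\s w(R')$, with the same error. On the support of $\pi_\s$ we have $k-k_\s=O(\nu^{3/4})$.

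For $y=\pi_0w$ we have $|y|\lea\de'r^{1/2}$ and $|y_{rr}|\lea\sqrt\nu\,\de'r^{1/2}$. Interpolation on an interval of length $\nu^{-1/5}$ gives $|y_r|\lea\de'\nu^{1/10}$ there.

Thus, for each $\la_\s\le\om$, with $b_\s:=\pi_\s w(0,R')$ and $k_0=0$,
\EQ{\label{piece}
 \pi_\s w=b_\s e^{-k_\s(r-R')-i\la_\s t}+O(\de'\nu^{1/20})\qquad(|t|\le L,\ R'\le r\le L).}

Next let $k_\s>\ka-g$. We use the free Green function on $(0,\I)$, and the bound $|f|\lec A^{1/2}e^{-\ka r}$ for $r\le R'$ on the window. This gives
\[ |b_\s|\lea A^{1/2}e^{2gR'}\de'+\de'^{\,p}\le A^{1/4}\de',\]
if $g$ is small in terms of $C_0$. So these terms can be dropped.

It remains to bound $(1-P)w$. If $j=0$, or more generally if $\de'\ge A^{p}$, then Lemma \ref{lem:spec} bounds it by $\de'\nu^{1/20}$. For $j\ge1$ we now fix $C_0$ so that $2\le\ka C_0<p$, and then $\de'\ge A^p$ always holds. Hence $w$ is the sum of the terms \eqref{piece} with $k_\s\le\ka-g$, up to $O(\de'\nu^{1/20})$.

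For $R'\le r\le\min(R,L)$ we have $|w|\lec\fy$ at all times. By \eqref{piece},
\EQ{\label{coef} |b_\s|e^{-k_\s(r-R')}\lec\fy(r)+\de'\nu^{1/20}.}
First freeze at a time when $|\tilde w(R')|\ge A^\eta\de'/2$. Then some $|b_\s|\gtrsim A^\eta\de'$ with $k_\s\le\ka-g$. For small $\eta$, this contradicts \eqref{coef} at $r=R'+2\eta\ell/g$. The bound on $R$ follows.

Now, for any freezing time, \eqref{coef} at $r=R$ shows that $c_\s:=b_\s e^{-k_\s(R-R')}/\de$ is bounded. Adding $\fy$ gives the formula for $v$. Finally, if we freeze at a time when $|\tilde w(R)|\ge\de/2$, then $|\sum c_\s|\ge1/2-o(1)$.
\end{proof}

\section{Rigidity near the solitons}
We now derive a contradiction from \eqref{nondeg}. For large $\xi$, let
\[ \psi:=\psi^0-\cG(\om+\xi^2)\mathbf V\psi^0,\qquad\psi^0:=(e^{-i\xi r}-e^{i\xi r},0).\]
This is a Dirichlet solution of the homogeneous system in \eqref{lineq} at $\la=\om+\xi^2$. It satisfies
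\EQ{\label{psi}
 \psi=\psi^0+O(1/\xi),\qquad\psi=(e^{-i\xi r}+s(\xi)e^{i\xi r},0)+O(e^{-cr}).}
The second formula may be differentiated in $\xi$, and all derivatives of $s$ are bounded. For $\chi$, bounded $t_0$ and $r_0\lec\ell$ to be chosen, put
\[ \mathbf\Psi=(\Psi_1,\Psi_2):=\frac1N\int\chi(\xi/N)e^{i\xi r_0}\psi(\xi,r)e^{-i\om t-i\xi^2(t-t_0)}d\xi.\]
Green's formula gives
\EQ{\label{orth} \iint\mathbf S\cdot\overline{\mathbf\Psi}\,dr\,dt=0.}
We have $N=A^{-o(1)}$ and $\|\mathbf\Psi(\cdot,r)\|_{L^1_t}\lea\LR{r}^{1/2}$. The function $\mathbf\Psi$ is orthogonal in $t$ to every function with spectrum in a fixed bounded set. It is $O((N|t-t_0|)^{-M})$ where $N|t-t_0|\gg1+r+r_0$.

\subsection{Reduction to the nodes and the shell}
In $r\le R'$, the polynomial $S_\flat(Pw)$ contributes $0$ to \eqref{orth}. By Lemma \ref{lem:spec}, $S_\flat(w)$ then contributes $O(A^{1/4}\er)$. It remains to consider $S-S_\flat=r^{1-p}\cR(\fy,w)$ near each node $r_i$. By \eqref{rem}, the region $|r-r_i|\ge A^{1/2}$ contributes $O(A^{p+1+c})$. In the rest we may replace $\fy$ by $\fy'(r_i)(r-r_i)$, and $w$, $r^{1-p}$, $\mathbf\Psi$ by their values at $r_i$, with the same error. Then \eqref{rem} evaluates the integral in $r$.

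The function $\im\tilde w(t,r_i)/A$ is bounded on $\R$. On the window it equals $\im w(t,r_i)/A$, and hence its own image under $P$, up to $O(A^c)$. So for $|t|\le L$ it equals $y_i(t)+O(A^c)$, where $y_i$ is a real trigonometric polynomial with boundedly many terms, bounded coefficients and bounded frequencies.

In $r\ge R'$, the whole contribution is $O(A^c\er)$ by \eqref{ext} if there is no shell. If there is a shell, the same is true for $r\ge L$. For $R'\le r\le L$ we insert \eqref{psi} and Lemma \ref{lem:shell}; the error is $\lea\de'^{\,p}(\nu^{1/20}L^{3/2}+A^c)$. After this substitution, the terms $\cN(\fy)$ and $\cN'(\fy)w$ have bounded spectrum. Thus \eqref{orth} becomes
\EQ{\label{key} A^{p+1}I_{\rm node}+\de^pI_{\rm shell}=O(A^c\er),}
where
\begin{align*}
 I_{\rm node}&:=ic_p\sum_{i=1}^j\frac{r_i^{1-p}}{|\fy'(r_i)|}\int|y_i|^py_i\,\overline{(\Psi_1-\Psi_2)}(t,r_i)\,dt,\\
 I_{\rm shell}&:=\int_{R'}^L\int r^{1-p}F(U(t,r-R))\,\overline{(\Psi_0+\Psi_{\rm ref})}\,dt\,dr.
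\end{align*}
Here $\Psi_0$ is given by \eqref{Psi0} with $x_0=r_0-R$. The reflected wave $\Psi_{\rm ref}$ is the same integral with $s(\xi)e^{i\xi(r+r_0)}$ in place of $e^{-i\xi(r-r_0)}$. The first term of \eqref{key} is absent if $j=0$, and the second is absent if there is no shell.

We now fix $\eta$ so small that the right side of \eqref{key} is $O(A^{c/2})$ times the larger of the prefactors that are present. This is possible because $\de'\le A^{-C\eta}\de$. Note that $A^{c/2}=O(N^{-\I})$.

\begin{lem}\label{lem:loc}
For any $\e>0$, up to $O(N^{-\I})$, we may insert $\zeta(N^{2-\e}(t-t_0))$ in both $I_{\rm node}$ and $I_{\rm shell}$. At the same time we may restrict $I_{\rm shell}$ smoothly to $-C_*\le x\le N^{1/2}$, for a large constant $C_*$.
\end{lem}
\begin{proof}
For $x\le1-C_*$, the first term of $U$ dominates on $|\im t|\le1$. So $F(U)$ is holomorphic in $t$ there, and this region contributes $O(A^{-C}e^{-cN^2})=O(N^{-\I})$. For $x\gtrsim N^{1/2}$,
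\[ |U_t|\lec x^{-7/4}\max_\s k_\s^{1/4}e^{-k_\s x/2}=x^{-7/4}O(N^{-\I}),\]
because each $k_\s$ is negligible or moderate. By \eqref{mult}, this region is $O(N^{-\I})$ too.

In the remaining region and at the nodes, the test functions are $O(N^{-\I})$ for $|t-t_0|\ge N^{-1/4}$. The intermediate times in $I_{\rm shell}$ are handled by Lemma \ref{lem:quiet}. Each $y_i\not\equiv0$ has boundedly many complex zeros near $t_0$, at negligible or moderate distance from it. So around each intermediate time, $|y_i|^py_i$ extends to a bounded holomorphic function on a disc of radius $|t-t_0|/2$. Integration by parts in $t$ finishes the proof.
\end{proof}

We also use the following observation. For $|t-t_0|\le2N^{-2+\e}$, a term in the test function with the phase $e^{\pm i\xi\rho}$, where $\rho\gtrsim\ell$, is $O(\ell^{-M})$ for all $M$, uniformly in $N$. This follows by integration by parts in $\xi$. By the choice of $N$, such a term is $O(N^{-\I})$.

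\subsection{The shell dominates}
Suppose that $j=0$, or that there is a shell with $\de^p\ge A^{p+1}$. Freeze so that the limit of $U$ has at least two frequencies. Take $t_0$, $x_0$, $\chi$, $\e$ from Proposition \ref{prop:emit}, and let $r_0=R+x_0\sim\ell$. By Lemma \ref{lem:loc} and the observation, the nodes and $\Psi_{\rm ref}$ contribute $O(N^{-\I})$, and $I_{\rm shell}=I_0+O(N^{-\I})$. Then \eqref{key} gives $I_0=O(N^{-\I})$, contradicting Proposition \ref{prop:emit}.

\subsection{The nodes dominate}
In the remaining case $j\ge1$, and we freeze at $t_A$. We shall take $r_0$ to be a node. Then $I_{\rm shell}=O(N^{-\I})$ by Lemma \ref{lem:loc} and the observation. So \eqref{key} gives $I_{\rm node}=O(N^{-\I})$.

By \eqref{wlim} and \eqref{nondeg}, some $y_i$ converges to a non-zero trigonometric polynomial of mean zero. Hence it has a bounded real zero $t_0$, at which one of its derivatives is bounded below. For each $i$, let $m_i$ be the order of the first moderate Taylor coefficient $b_i$ of $y_i$ at $t_0$. If there is none, then $y_i$ is negligible near $t_0$, since it solves a differential equation of bounded order with bounded coefficients.

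Insert the cutoff $\zeta(N^{1/4}(t-t_0))$, and drop the negligible Taylor terms. If $m_i=0$, the $i$-th node contributes $O(N^{-\I})$. If $m_i=m\ge1$, then $|y_i|^py_i$ equals $|b_i|^pb_i|t-t_0|^{mp}(t-t_0)^m$ times a smooth factor equal to $1$ at $t_0$. Its integral against $e^{i\xi^2(t-t_0)}$ is
\[ C_m|b_i|^pb_i\,\xi^{-2m(p+1)-2}(1+o(1)),\]
where $C_m\ne0$ because $mp\notin\Z$.

Among the nodes with the least $m_i\ge1$, let $r_0$ be one with the largest $|b_i|$. Take $\chi\ge0$, $\chi\ne0$. By \eqref{psi},
\[ e^{i\xi r_0}(\psi_1-\psi_2)(\xi,r_i)=e^{i\xi(r_0-r_i)}-e^{i\xi(r_0+r_i)}+O(1/N).\]
After integration in $\xi$, only the non-oscillating term with $r_i=r_0$ survives at the leading order. Hence $|I_{\rm node}|\ge N^{-C}$, a contradiction. This completes the proof of Theorem \ref{rigid}.

\section{Scattering to the solitons}\label{s:last}
We finish the proof of Theorems \ref{main} and \ref{main2}. Suppose that \eqref{bup} fails. By Section \ref{s:bup}, $u$ is global and bounded in $H^1$, and Theorem \ref{rigid} applies to each non-zero limit $u_\I$ in Proposition \ref{prop:cpt}.

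In Theorem \ref{main2}, the second alternative of Theorem \ref{rigid} is excluded by assumption. In Theorem \ref{main}, \eqref{decouple} gives
\[ \bE(u_\I)\le\bE(u)<\sE_1(\bM(u))\le\sE_1(\bM(u_\I)).\]
This excludes the second alternative, the excited states and $0$. So in both theorems, every limit point of $u(t)-e^{it\Delta}u_+$ in $\dot H^1$ is a soliton of the asserted kind.

By \eqref{decouple}, all these limit points have the same energy. Since each $\sE_j$ is strictly monotone, they lie on finitely many disjoint circles $\{e^{i\theta}Q\}$. The set of limit points is connected, so it lies on one circle. This is \eqref{scat}. Negative times are treated by time reversal.

Finally, let $Q=Q_j[z]$ with $j\ge1$ and $z>0$ small. Take $Q+i\tau\phi_0$, normalized to have the mass of $Q$. For small $\tau\ne0$ its energy is less than $\bE(Q)$, because $e_0<e_j$. Suppose that the solution with this datum stays in a small $H^1$ neighborhood of $\{e^{i\theta}Q\}$ for $t\ge0$. Then $\phi_j$ is the dominant mode of $u_\I$, and $\bE(u_\I)<\sE_j(\bM(u_\I))$ as above. This contradicts both alternatives of Theorem \ref{rigid}. Hence $Q$ is orbitally unstable. \qed

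\end{document}
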